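\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\nr}{nr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbf S}
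\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bd}{\mathbf d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Exceptional zeros for abelian surfaces]{On exceptional zeros of anticyclotomic $p$-adic $L$-functions of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a modular abelian surface over $\Q$ with $\End_\Q A=\Z$, and let $p$ be an odd prime of ordinary reduction which divides the conductor exactly once. We prove the anticyclotomic exceptional zero conjecture for $A$ over every imaginary quadratic field $K$ in which the bad primes split. The $p$-adic $L$-function has at least a double zero, and its second derivative is the central $L$-value times the predicted $\cL$-invariants. These are non-zero for all $K$ with at most one exception. The proof expresses the $\cL$-invariant of $A$ through Fourier coefficients of a Siegel modular form of weight two.
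\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $A$ be a modular abelian surface over $\Q$ with $\End_\Q A=\Z$, let $N$ be its conductor and let $p$ be an odd prime dividing $N$ exactly once. The connected part of the reduction of $A$ at $p$ is then an extension of an elliptic curve by a one-dimensional torus. We suppose that this elliptic curve is ordinary. Thus the Euler polynomial of $A$ at $p$ is
\[
(1-\beta T)(1-\alpha T)(1-p\alpha^{-1}T)
\]
with $\beta=\pm1$ and a $p$-adic unit $\alpha$. Let $K$ be an imaginary quadratic field in which all prime divisors of $N$ split, write $p\cO_K=\fp\bar\fp$, and let $\chi$ be a ring class character of $K$ of conductor prime to $p$. The central values of the twists of $L(A/K,\chi,s)$ along the anticyclotomic $\Z_p$-extension are interpolated by a $p$-adic $L$-function $L_p(A/K,\chi,s)$ (see Prop.~\ref{prop:interpol}). With $z=\chi(\fp)$ one has
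\[
L_p(A/K,\chi,0)=(1-\beta z)(1-\beta z^{-1})\Bigl(1-\frac z\alpha\Bigr)^2\Bigl(1-\frac1{z\alpha}\Bigr)^2L(A/K,\chi,1).
\]
If $z=\beta$, for instance if the torus is split and $\chi$ is trivial, then the first two factors vanish. The \emph{exceptional zero conjecture} describes what replaces the formula in such a case. It goes back to Mazur, Tate and Teitelbaum \cite{MTT}; Greenberg \cite{Gr} extended it to ordinary motives, and Bertolini and Darmon \cite{BD1} stated the anticyclotomic version for elliptic curves. For $A$ it takes the form
\begin{gather}
\ord_{s=0}L_p(A/K,\chi,s)\ge2,\label{eq:order}\\
L_p''(A/K,\chi,0)=2\,\cL_\fp(A)\,\cL_{\bar\fp}(A)\,(1-\beta/\alpha)^4\,L(A/K,\chi,1).\label{eq:leading}
\end{gather}
The $\cL$-invariants are $\cL_{\mathfrak q}(A)=\ell_{\mathfrak q}(q_A)/\ord_p(q_A)$. Here $\ell_{\mathfrak q}$ is the component at $\mathfrak q$ of the anticyclotomic logarithm, and $q_A$ is the Kummer class of a two-dimensional subquotient of the Tate module of $A$. It plays the role of the Tate period (see section~\ref{ss:linv}).

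We prove \eqref{eq:order} and \eqref{eq:leading} with no further assumption (Theorem~\ref{thm:main}). In particular nothing is required of the residual representation of $A$ or of the geometry of the eigenvariety. For given $A$ and $p$ the $\cL$-invariants vanish for at most one field $K$. For all other $K$ the order of vanishing is therefore equal to $2$ if and only if $L(A/K,\chi,1)\ne0$ (Cor.~\ref{cor:exact}).

As far as we know, formulas of this kind were available only for abelian varieties attached to forms on $\GL_2$. The cyclotomic case is due to Greenberg and Stevens \cite{GS}; for totally real fields see \cite{Sp} and \cite{BDJ}. The anticyclotomic case is due to Bertolini and Darmon \cite{BD2}; for totally real fields see \cite{BG} and \cite{Xi}. For Siegel modular forms of cohomological weight, Rosso \cite{Ro} computed $\cL$-invariants in families, Liu and Rosso \cite{LR} proved a trivial zero formula for the standard $L$-function, and \cite{GOR} treats an exceptional zero for $\GSp_4\times\GL_2$ at Yoshida lifts. Abelian surfaces correspond to forms of weight two, which are not cohomological. Their anticyclotomic $p$-adic $L$-functions were constructed by Hsieh and Yamana \cite{HY} for squarefree $N$ and $p\nmid N$, where no exceptional zero occurs.

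We outline the proof. As in \cite{HY}, the function $L_p$ is built from Fourier coefficients of a Siegel modular form $F$, and the link with $L$-values is the formula of Furusawa and Morimoto \cite{FM}. The local component at $p$ is induced from a twist of the Steinberg representation of $\PGL_2(\Q_p)$. It follows that the Fourier coefficients of $F$ define measures $\mu_t$ on all of $\PP^1(\Q_p)$. Their restrictions to $\Z_p^*$ give the $p$-adic $L$-function. Their values on $\Z_p$ give the complex value without the vanishing Euler factors; we take this device from Spie{\ss} \cite[\S\S3.5, 4.6]{Sp}. The local computations are in chapter~\ref{s:local}. Their main point is a comparison of the vectors with Hecke eigenvalues $\alpha$ and $p/\alpha$. It is needed because complex conjugation does not preserve ordinarity.

In chapter~\ref{s:zeros} we compute the derivative of a system of measures $\mu_t$ which admits an infinitesimal deformation. The use of the weight for this purpose is the idea of Greenberg and Stevens, in the infinitesimal form of \cite{BDI} and \cite{GR}. The deformation of $F$ that we need leaves the scalar weights, and $F$ is not known to deform as an eigenform in that direction. In chapter~\ref{s:ezc} we use the monodromy of $A$ to prove an exact relation in the big Hecke algebra. It shows that \emph{any} lift of $F$ within its generalized eigenspace is an eigenvector for the one operator which matters.

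\medskip
\paragraph{\it Notation}
We fix an isomorphism $\C\cong\Qpb$. A bar over a number denotes complex conjugation, so $\bar\alpha=p/\alpha\ne\alpha$. We let $E\subset\Qpb$ be a finite extension of $\Q_p$, enlarged whenever necessary, with ring of integers $\cO$. We normalize $\log_pp=0$. We write $\A_f$ for the finite adeles of $\Q$, $\varpi$ for the idele which is $p$ at $p$ and $1$ elsewhere, and $\psi$ for the character of $\A_f/\widehat\Z$ with $\psi(x)=e^{-2\pi ix}$ for $x\in\Q$.

Put $G=\GSp_4$. For $X$ in the group $\Sym$ of symmetric $2\times2$ matrices, $h\in\GL_2$ and $y\in\GL_1$ put
\[
\bn(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\quad
\bm(h)=\begin{pmatrix}h&0\\0&\det(h)\,{}^th^{-1}\end{pmatrix},\quad
\bd(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.
\]
For $S\in\Sym$ put $S^h=\det(h)^{-1}\,{}^thSh$. The products $\bn(X)\bm(h)\bd(y)$ with $h$ upper triangular form a Borel subgroup. Let $I\subset G(\Z_p)$ be the corresponding Iwahori subgroup, and let $I_2\subset\GL_2(\Z_p)$ consist of the matrices which are upper triangular modulo $p$. In $\GL_2(\Q_p)$ we put
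\[
g_{x,n}=\mat{p^n}x01,\qquad\delta=\mat p001,\qquad w=\mat0110.
\]
If a function $f$ on $\GL_2(\Q_p)$ is right invariant under $\mat1{\Z_p}01$ we define $(Uf)(h)=\sum_{x\bmod p}f(hg_{x,1})$.

Let $\cG$ be the compact group $K^*\A_f^*\backslash\A_{K,f}^*$, with Haar measure $dt$ of volume $1$, and let $\iota:\Q_p^*=K_\fp^*\to\cG$ be the natural map. There is a unique continuous homomorphism $\ell:\cG\to\Q_p$ with $\ell(\iota(x))=\log_px$ for $x\in\Z_p^*$. Its image $\Gamma$ is the Galois group of the anticyclotomic $\Z_p$-extension. Its components above $p$ are $\ell_\fp=\ell\circ\iota$ and $\ell_{\bar\fp}=-\ell_\fp$. For $s$ near $0$ we put $\langle t\rangle^s=\exp_p(s\ell(t))$.

\section{Generalities on Siegel modular forms}

\subsection{Fourier coefficients}
For $j\ge0$ let $\varrho_j$ be the representation $\Sym^{2j}\otimes\det^{-j}$ of $\GL_2$, and let $\pr$ be the coordinate of its highest weight vector. For $b=\mat{b_1}*0{b_2}$ we have $\pr\circ\varrho_j({}^tb)=(b_1/b_2)^j\pr$. For $k\ge2$ let $\cS_{k,j}$ be the space of holomorphic cusp forms of weight $(k+2j,k)$ with trivial central character. Its elements are functions $F(Z,g)$ of a point $Z$ of the Siegel half space and of $g\in G(\A_f)$, with values in $\varrho_j$, such that
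\[
F(\gamma Z,\gamma g)=\mathrm{sim}(\gamma)^{-k-j}\det(CZ+D)^{k+j}\varrho_j(CZ+D)F(Z,g)
\]
for $\gamma=\mat**CD\in G(\Q)$ of positive similitude. The group $G(\A_f)$ acts smoothly by right translation. Write $F(Z,g)=\sum_{S>0}a(F;S,g)e^{2\pi i\tr SZ}$. Then $a(F;S,\bn(X)g)=\psi(\tr SX)\,a(F;S,g)$. For $h\in\GL_2(\A_f)$ and $y\in\A_f^*$ put
\[
c(F;S,h,y)=|y|^{-k-j}\pr\bigl(\varrho_j({}^th_p)\,a(F;S,\bm(h)\bd(y))\bigr).
\]
The transformation law gives
\begin{equation}\label{eq:rat}
c(F;S,\gamma h,ry)=c(F;rS^\gamma,h,y)\qquad(\gamma\in\GL_2(\Q)^+,\ r\in\Q_{>0}).
\end{equation}
Suppose that $F$ is $I$-invariant. Then
\begin{equation}\label{eq:weight}
c(F;S,hb,y)=(b_1/b_2)^jc(F;S,h,y)\qquad\text{for }b=\mat{b_1}*0{b_2}\in\GL_2(\Z_p).
\end{equation}
Define the Hecke operators
\[
U_1=p^{k+j-3}[I\bd(p)I],\qquad U_2=p^{k+2j-3}[I\bd(p)\bm(\delta)I],\qquad U=U_2U_1^{-1}.
\]
The first double coset has $p^3$ representatives $\bn(X)\bd(p)$. The second has, for each $x$ modulo $p$, $p^3$ representatives $\bn(X)\bm(g_{x,1})\bd(p)$. In both cases $X\in\Sym(\Z_p)$. Hence if $y_pS^{h_p}\in\Sym(\Z_p)$ we get
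\begin{equation}\label{eq:hecke}
\begin{split}
c(U_1F;S,h,y)&=c(F;S,h,y\varpi),\\
c(U_2F;S,h,y)&=\textstyle\sum_{x\bmod p}c(F;S,hg_{x,1},y\varpi).
\end{split}
\end{equation}

\subsection{Hida families}\label{ss:hida}
From now on $k\equiv2$ and $j\equiv0$ modulo $p-1$. Fix an integer $M\ge3$ prime to $p$. Consider the forms in $\cS_{k,j}$ of principal level $M$ away from $p$ and of level $I$ at $p$. Let $\cS_{k,j}^{\ord}$ be the sum of the generalized eigenspaces on which the eigenvalues of $U_1$ and $U_2$ are $p$-adic units. For a prime $v\nmid Mp$ put $T_v=v^{-1}[G(\Z_v)\bd(v)G(\Z_v)]$. We regard $\Lambda=\cO[[Y_1,Y_2]]$ as a ring of functions of $(k,j)$ by putting $1+Y_1=(1+p)^{k-2}$ and $1+Y_2=(1+p)^j$. We need Hida theory in the following form (\cite{Hi}, \cite{Pi}; see also \cite[\S1]{LR}).

\begin{theorem}\label{thm:hida}
There is a finitely generated torsion free $\Lambda$-module $\bS$, with $\bS[1/p]$ projective over $\Lambda[1/p]$, on which the $T_v$ and $U_1^{\pm1},U_2^{\pm1}$ act by commuting operators, and which has the following properties.

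\noindent{\rm(a)} For each weight there is a Hecke equivariant injection $\cS_{k,j}^{\ord}\to\bS\otimes_{\Lambda,(k,j)}\Qpb$. For given $j$ it is bijective if $k$ is large.

\noindent{\rm(b)} There are $\Lambda$-linear maps $c(\,\cdot\,;S,h,y):\bS\to\Lambda$ which specialize to the maps defined above. For fixed $F\in\bS$ the difference $c(F;S,hu,y)-c(F;S,h,y)$ tends to $0$, uniformly in $S,h,y$, as $u\to1$ in $\GL_2(\Z_p)$.
\end{theorem}

Here $\bS$ is the submodule of the free module of ordinary $\Lambda$-adic cusp forms fixed by the finite group of tame diamond operators. Concerning (b), formula \eqref{eq:rat} reduces us to $h\in\GL_2(\widehat\Z)$ and $y\in\widehat\Z^*$. Then $c(F;S,h,y)$ is a coefficient of the $q$-expansion of $F$ at the cusp of the Igusa tower labelled by $(h,y)$. The uniform continuity holds because, modulo an open ideal of $\Lambda$, only a finite layer of the tower is involved. The weights in the second half of (a) are Zariski dense, so \eqref{eq:rat}--\eqref{eq:hecke} hold on $\bS$.

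Now let $S$ be the matrix of the norm form of $\cO_K$, and identify $K^*$ with $\{h\in\GL_2(\Q)\mid S^h=S\}$. For $F$ in $\cS_{k,j}^{\ord}$ or in $\bS$ we define
\[
C(F;h)=c(U_1^{-n}F;S,h,\varpi^n),
\]
where $n$ is so large that $p^nS^{h_p}\in\Sym(\Z_p)$. By \eqref{eq:hecke} this is independent of $n$. The next lemma restates \eqref{eq:rat}--\eqref{eq:hecke} and Theorem~\ref{thm:hida}.

\begin{lemma}\label{lemma:C}
The function $C(F;\,\cdot\,)$ on $\GL_2(\A_f)$ is $p$-adically bounded. It is left invariant under $K^*\A_f^*$ and right invariant under an open subgroup of the prime-to-$p$ part of $\GL_2(\A_f)$. It satisfies \eqref{eq:weight} and $C(UF;\,\cdot\,)=UC(F;\,\cdot\,)$. Moreover $C(F;hu)-C(F;h)\to0$ uniformly in $h$ as $u\to1$ in $\GL_2(\Z_p)$.
\end{lemma}

\section{Local distributions and Bessel integrals}\label{s:local}

\subsection{Representations of type IIa}
Let $\sigma$ be the space of locally constant functions on $\PP^1(\Q_p)$ modulo constants, with the action $(\sigma(h)\phi)(x)=\beta^{\ord_p\det h}\phi(h^{-1}x)$. Let $P^-$ be the parabolic subgroup of block lower triangular matrices in $G(\Q_p)$. Let $\pi_p$ be the representation obtained by normalized induction from the unitary representation
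\[
\bm(h)\bd(y)\mapsto(\alpha/\sqrt p)^{\ord_py}\,\sigma(h)
\]
of $P^-$. It is irreducible and tempered, of type IIa in the tables of \cite{RS1}. It is the only member of the $L$-packet attached to $A/\Q_p$. By the Bruhat decomposition $\dim\pi_p^I=4$. We let $U_1,U_2,U$ act on $\pi_p^I$ with the normalization of weight $(k,j)=(2,0)$.

In this section and the next, $S$ denotes a matrix $\mat0rr0$ with $r\in\Z_p^*$. Let $\cl:\pi_p\to\cB$ be the largest quotient on which each $\bn(X)$ acts by $\psi(\tr SX)$. For $a\in\Q_p^*$ the element $\bm(\diag(a,1))$ acts on $\cB$, and we denote this operator by $[a]$. For $\varphi\in\pi_p^I$ and $h\in\GL_2(\Q_p)$ put
\[
c_\varphi(h)=p^{2n}\cl\bigl(\bm(h)\bd(p^n)U_1^{-n}\varphi\bigr)\qquad\text{if }p^nS^h\in\Sym(\Z_p).
\]
As in \eqref{eq:hecke}, this does not depend on $n$, and $c_{U\varphi}=Uc_\varphi$. The function $c_\varphi$ is right $I_2$-invariant and satisfies $c_\varphi(\diag(a,1)h)=[a]c_\varphi(h)$.

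A function $\Phi\in C_c^\infty(\Sym(\Q_p),\sigma)$ defines a vector $\varphi_\Phi\in\pi_p$, supported on the open cell, with $\varphi_\Phi(\bn(X))=\Phi(X)$. Its class depends only on $J(\Phi)=\int\Phi(X)\psi(-\tr SX)\,dX$. So there is a linear map
\[
\Delta:\sigma\longrightarrow\cB,\qquad\Delta(J(\Phi))=\cl(\varphi_\Phi),
\]
and it commutes with the diagonal torus. Let $\varphi_1$ be the vector attached to $\Phi_1=1_{\Sym(\Z_p)}\otimes1_{\Z_p}$.

\begin{lemma}\label{lemma:cell}
We have $\varphi_1\in\pi_p^I$, $U_1\varphi_1=\alpha\varphi_1$ and $U\varphi_1=\beta\varphi_1$. Furthermore $c_{\varphi_1}(h)=\beta^{\ord_p\det h}\Delta(1_{h\Z_p})$.
\end{lemma}

\begin{proof}
The vector $\varphi_1$ has support $P^-I$, and $1_{\Z_p}$ is fixed by $P^-\cap I$. Hence $\varphi_1$ is $I$-invariant. The Levi subgroup acts by
\[
(\bm(h)\bd(p^n)\Phi)(X)=(p\alpha)^n\sigma(h)\Phi\bigl(p^{-n}\det(h)h^{-1}X\,{}^th^{-1}\bigr).
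\]
Summing over coset representatives, and using $\sum_x\sigma(g_{x,1})1_{\Z_p}=\beta1_{\Z_p}$, we get $U_1\varphi_1=\alpha\varphi_1$ and $U_2\varphi_1=\alpha\beta\varphi_1$. If $p^nS^h$ is integral the same formula gives $J(\bm(h)\bd(p^n)\Phi_1)=(\alpha/p^2)^n\sigma(h)1_{\Z_p}$.
\end{proof}

\subsection{Comparison of eigenvectors}
Let $\mathrm{Si}$ and $\mathrm{Kl}$ be the Siegel and Klingen parahoric subgroups of $G(\Z_p)$ containing $I$. The first contains $\bm(\GL_2(\Z_p))$.

\begin{lemma}\label{lemma:chain}
The vector $\varphi_1$ extends to a basis $\varphi_1,\dots,\varphi_4$ of $\pi_p^I$ on which $(U_1,U)$ has the eigenvalues
\[
(\alpha,\beta),\quad(\beta,\alpha),\quad(\beta,\bar\alpha),\quad(\bar\alpha,\beta),
\]
such that $\mathrm{Kl}$ fixes $\varphi_1+\varphi_2$ and $\varphi_3+\varphi_4$, while $\mathrm{Si}$ fixes $\varphi_2+\varphi_3$.
\end{lemma}

\begin{proof}
The operators $U_1^{\pm1}$ and $U^{\pm1}$ generate the commutative subalgebra in the Bernstein presentation of the Iwahori--Hecke algebra \cite{Lu}. Let $(u_1,u)$ be a character of it. The simple reflection in $\mathrm{Kl}$ sends it to $(u,u_1)$, and its value on the corresponding coroot is $x=u_1/u$. The simple reflection in $\mathrm{Si}$ sends it to $(u_1,p/u)$, and its value on the coroot is $x=u^2/p$.

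Let $s$ be one of these reflections and $\varphi$ an eigenvector with $x\ne1,p,p^{-1}$. Put $y=(p-1)/(1-x^{-1})$. By the Bernstein relation $\varphi'=[IsI]\varphi-y\varphi$ transforms by the reflected character. It is non-zero, because the eigenvalues of $[IsI]$ lie in $\{p,-1\}$ and $y$ does not. The vector $(1+[IsI])\varphi=(1+y)\varphi+\varphi'$ is fixed by the parahoric subgroup, and $1+y\ne0$. We apply this three times, starting with $\varphi_1$. The values of $x$ are $\alpha/\beta$, $\alpha/\bar\alpha$ and $\beta/\bar\alpha$. They are allowed since $|\alpha|=\sqrt p$ and $\alpha\ne\bar\alpha$.
\end{proof}

Write $c_i=c_{\varphi_i}$ and let $u_i$ be the eigenvalue of $U$ on $\varphi_i$. Since $Uc_i=u_ic_i$, the formula
\[
\nu_i(x+p^n\Z_p)=u_i^{-n}c_i(g_{x,n})
\]
defines a $\cB$-valued distribution on $\Q_p$. We have $\nu_1(X)=\Delta(1_X)$ and
\begin{equation}\label{eq:units}
\nu_i(\Z_p^*)=(1-u_i^{-1}[p])\,\nu_i(\Z_p).
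\end{equation}
For a character $\omega$ of $\Z_p^*$ of conductor $p^n$ put $\nu_i(\omega)=\int_{\Z_p^*}\omega\,d\nu_i$ and
\[
\cE(\alpha,\omega)=\begin{cases}\alpha^{-n}&\text{if }n>0,\\(1-\alpha^{-1}[p])(1-\alpha^{-1}[p]^{-1})&\text{if }n=0.\end{cases}
\]

\begin{prop}\label{prop:compare}
There are a constant $\kappa_0\in\C^*$ and elements $y_\omega\in\cB$ such that for all $\omega$
\[
\nu_1(\omega)=\cE(\alpha,\omega)\,y_\omega,\qquad\nu_4(\omega)=\kappa_0\,\cE(\bar\alpha,\omega)\,y_\omega.
\]
\end{prop}

\begin{proof}
Let $\varphi$ be fixed by $\mathrm{Kl}$. Write $I=I^+I^-$, where $I^+$ is the intersection of $I$ with the unipotent radical of our Borel subgroup and $I^-$ its intersection with the opposite Borel subgroup. We have $\bm(\delta)^{-1}I^-\bm(\delta)\subset\mathrm{Kl}$. So the average $\varphi'$ of $\bm(\delta)\varphi$ over $I^+$ is $I$-invariant. The averages of $\bd(p)\varphi'$ and of $\bd(p)\bm(\delta)\varphi$ over $I^+$ agree, which means that $U\varphi=p\varphi'$.

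Let $x\in\Z_p^*$ and $n\ge1$. Then $p^nS^{g_{x,n}}$ is integral, so
\[
c_{U_1^nU\varphi}(g_{x,n})=p^{2n+1}\cl\bigl(\bm(g_{x,n})\bd(p^n)\varphi'\bigr).
\]
The right side is a linear combination of the classes of $\bm(g_{x',n+1})\bd(p^n)\varphi$ with $x'\equiv x\bmod p^n$. These classes are zero, since $\varphi$ is fixed by $\bn(\Sym(\Z_p))$ whereas $p^nS^{g_{x',n+1}}$ has the non-integral entry $2rx'/p$. Taking $\varphi=\varphi_1+\varphi_2$ and $\varphi=\varphi_3+\varphi_4$ we obtain
\begin{equation}\label{eq:klingen}
\beta\nu_1+\alpha\nu_2=0,\qquad\beta\nu_4+\bar\alpha\nu_3=0\qquad\text{on }\Z_p^*.
\end{equation}

Next, $c=c_2+c_3$ is right $\GL_2(\Z_p)$-invariant. The function $c'(h)=c(h\delta^{-1})$ is right $I_2$-invariant and $Uc'=pc$. As $U$ is invertible on $I_2$-invariant functions, we get $c'=\bar\alpha c_2+\alpha c_3$. Hence $(\alpha-\bar\alpha)c_2=\alpha c-c'$, that is,
\[
(1-\bar\alpha/\alpha)\,\nu_2(x+p^n\Z_p)=\alpha^{-n}\bigl(c(g_{x,n})-\alpha^{-1}c(g_{x,n-1})\bigr).
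\]
Put $y'_\omega=\sum_{x\in(\Z/p^n)^*}\omega(x)c(g_{x,n})$ if $\omega$ has conductor $p^n>1$, and put $y'_1=c(1)$. We claim that $(1-\bar\alpha/\alpha)\nu_2(\omega)=\cE(\alpha,\omega)y'_\omega$. For $n>0$ this holds because $c(g_{x,n-1})$ depends only on $x$ modulo $p^{n-1}$. For $n=0$ it follows from the case $x=n=0$ of the last display and \eqref{eq:units}. In the same way $(1-\alpha/\bar\alpha)\nu_3(\omega)=\cE(\bar\alpha,\omega)y'_\omega$. Now apply \eqref{eq:klingen}.
\end{proof}

\subsection{Local Bessel integrals}
Let $v$ be any prime and let $\pi_v$ be an irreducible tempered representation of $G(\Q_v)$ with trivial central character. Let $S\in\Sym(\Q_v)$ be invertible and let $\chi$ be a unitary character of $T_S=\{h\mid S^h=S\}/\Q_v^*$. Put
\[
\cJ_\chi(\varphi,\varphi')=\int_{T_S}\int_{\Sym(\Q_v)}\langle\bn(X)\bm(t)\varphi,\varphi'\rangle\,\psi(-\tr SX)\,\chi(t)\,dX\,dt.
\]
The inner integral means the integral over any sufficiently large lattice. The outer integral converges absolutely \cite{Li}.

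For $v=p$, and $S$ as before, $\cJ_\chi$ is a hermitian form on $\cB$ which satisfies $\cJ_\chi([a]x,y)=\chi(a)^{-1}\cJ_\chi(x,y)$. For $|z|=1$ put
\[
e(z)=(1-z/\alpha)(1-z^{-1}/\alpha),\qquad L(z)=|e(z)|^{-2}\,|1-\beta z/p|^{-2}.
\]
Note that $L(z)$ is the Euler factor at $p$ of $L(A/K,\chi,1)$ if $\chi$ is unramified at $p$ and $\chi(\fp)=z$.

\begin{prop}\label{prop:localint}
There is a constant $\kappa_1\in\C^*$ with the following properties.

\noindent{\rm(a)} If $\chi$ has conductor $p^n>1$ then $\cJ_\chi(\nu_1(\chi),\nu_4(\chi))=\kappa_1(p/\alpha)^{2n}$.

\noindent{\rm(b)} If $\chi$ is unramified and $z=\chi(p)$ then $\cJ_\chi(\nu_1(\Z_p),\nu_4(\Z_p))=\kappa_1e(z)^2L(z)$.
\end{prop}

\begin{proof}
We have $\langle\varphi_\Phi,\varphi_{\Phi'}\rangle=\int\langle\Phi(X),\Phi'(X)\rangle\,dX$. Hence
\[
\cJ_\chi(\Delta\phi,\Delta\phi)=\int_{\Q_p^*}\langle\sigma(\diag(a,1))\phi,\phi\rangle\,\chi(a)\,d^*a.
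\]
Identify $\sigma$ with $C_c^\infty(\Q_p)$. Its Kirillov model is given by $\phi\mapsto\beta^{\ord_py}|y|\widehat\phi(y)$, and the inner product is that of $L^2(\Q_p^*)$. Thus, for a suitable scaling of the inner product,
\[
\cJ_\chi(\Delta\phi,\Delta\phi)=\Bigl|\int_{\Q_p^*}\beta^{\ord_py}|y|\widehat\phi(y)\chi(y)\,d^*y\Bigr|^2,\qquad\vol(\Z_p^*)=1.
\]
In case (a) take $\phi=\chi1_{\Z_p^*}$. Then $\widehat\phi$ is supported on $p^{-n}\Z_p^*$, where $\widehat\phi\chi$ is a constant of modulus $p^{-n/2}$. So $\cJ_\chi(\nu_1(\chi),\nu_1(\chi))=p^n$. By Prop.~\ref{prop:compare} we have $\nu_4(\chi)=\kappa_0(\alpha/\bar\alpha)^n\nu_1(\chi)$, and (a) follows with $\kappa_1=\bar\kappa_0$.

In case (b) take $\phi=1_{\Z_p}$. We get $\cJ_\chi(\nu_1(\Z_p),\nu_1(\Z_p))=|1-\beta z/p|^{-2}$. By Prop.~\ref{prop:compare},
\[
\cJ_\chi(\nu_1(\Z_p^*),\nu_4(\Z_p^*))=\bar\kappa_0\,e(z)^2\,|e(z)|^{-2}\,\cJ_\chi(\nu_1(\Z_p^*),\nu_1(\Z_p^*)).
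\]
By \eqref{eq:units} this is the assertion multiplied by $|1-\beta z|^2$. So (b) holds for $z\ne\beta$. Both sides of (b) are continuous on the unit circle, so it holds for $z=\beta$ too.
\end{proof}

At the other split primes a qualitative statement is enough.

\begin{lemma}\label{lemma:tame}
Let $v$ be any prime, let $S=\mat0rr0$ with $r\in\Q_v^*$, and let $\varphi\in\pi_v$. Put $\chi_z(a)=\chi(a)z^{\ord_va}$. Then $z\mapsto\cJ_{\chi_z}(\varphi,\varphi)$ is the restriction to the unit circle of a rational function without poles on that circle.
\end{lemma}

\begin{proof}
We may assume that $\Z_v^*$ acts on $\varphi$ by $\chi^{-1}$. Put $\tau=\bm(\diag(v,1))$, and let $a_n$ be the inner integral at $\tau^n$. Up to a constant our function is the absolutely convergent series $\sum a_n(\chi(v)z)^n$, and $a_{-n}=\bar a_n$. It suffices to show that $a_n$ satisfies a linear recurrence for large $n$.

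For a lattice $\Xi\subset\Sym(\Q_v)$ let $\Pi_\Xi$ be the average of $\psi(-\tr SX)\bn(X)$ over $\Xi$, and let $\Xi^\perp$ be the dual lattice. For two vectors $\varphi',\varphi''$ the function $\langle\bn(X)\varphi',\varphi''\rangle$ is the Fourier transform of a complex measure $\lambda$ on $\Sym(\Q_v)$, and
\[
\vol(\Xi)\langle\Pi_\Xi\varphi',\varphi''\rangle=\lambda(S+\Xi^\perp)/\vol(\Xi^\perp).
\]
Suppose that both vectors are fixed by a compact open subgroup $H$ of the Levi subgroup. Then $\lambda$ is $H$-invariant, so it is a multiple of Haar measure on the open $H$-orbit of $S$. Hence the left side equals the inner integral as soon as $S+\Xi^\perp$ lies in this orbit.

Let $H$ be a principal congruence subgroup fixing $\varphi$. A symmetric matrix near $S$ has the form $y\,{}^thSh$ with $y$ near $1$ and $h=\mat1bc1$ near $1$. Its diagonal entries are $2ryc$ and $2ryb$. So if $\Xi^\perp=v^m\Sym(\Z_v)$ with $m$ large, and if $\Xi_n=\Xi+\tau^n\Xi\tau^{-n}$, then for every $n\ge0$ the set $S+\Xi_n^\perp$ lies in the orbit of $H\cap\tau^nH\tau^{-n}$. Since $\Pi_{\Xi_n}=\Pi_\Xi\tau^n\Pi_\Xi\tau^{-n}$ we obtain
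\[
a_n=v^n\vol(\Xi)\,\langle\tau^n\Pi_\Xi\varphi,\Pi_\Xi\varphi\rangle.
\]
For large $n$ this matrix coefficient is computed on a finite-dimensional subspace of a Jacquet module \cite[\S4]{Ca}. This gives the recurrence.
\end{proof}

\section{Special zeros of anticyclotomic measures}\label{s:zeros}

\subsection{Harmonic systems}
Let $\cU$ be an open subgroup of $\prod_{v\ne p}\cO_{K,v}^*$. The group $H=\cG/\cU\iota(\Z_p^*)$ is finite. We consider functions $f:\cG/\cU\times\PGL_2(\Q_p)\to E$ such that
\begin{equation}\label{eq:equiv}
f(t\iota(a),h)=\beta^{\ord_pa}f(t,\diag(a,1)h)\qquad(a\in\Q_p^*).
\end{equation}

\begin{definition}\label{def:harm}
{\rm(a)} A harmonic system is a bounded function $f$ as above such that, for each $t$, there is a measure $\mu_t$ on $\PP^1(\Q_p)$ of total mass $0$ with $f(t,h)=\mu_t(h\Z_p)$.

\noindent{\rm(b)} A deformation of $f$ with parameter $\kappa\in E$ is a function $f'$ satisfying \eqref{eq:equiv} and the following conditions.
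\begin{itemize}
\item[(i)] $f'(t,hb)=f'(t,h)+\log_p(b_1/b_2)f(t,h)$ for $b=\mat{b_1}*0{b_2}\in\GL_2(\Z_p)$.
\item[(ii)] $Uf'=f'+\kappa f$.
\item[(iii)] $f'(t,hu)-f'(t,h)\to0$ uniformly in $h$ as $u\to1$ in $\GL_2(\Z_p)$.
\end{itemize}
\end{definition}

A harmonic system defines a measure $\theta$ on $\cG/\cU$, and a number $\theta^\circ(\chi)$ for each character $\chi$ of $H$, by
\[
\theta(\phi)=\int_\cG\int_{\Z_p^*}\phi(t\iota(x))\,\mu_t(dx)\,dt,\qquad
\theta^\circ(\chi)=\int_\cG\chi(t)\,\mu_t(\Z_p)\,dt.
\]
By \eqref{eq:equiv} both integrands depend only on the class of $t$ in $H$, so the outer integrals are finite averages. They do not change if $\cU$ is shrunk. Since $\mu_t(p\Z_p)=\beta\mu_{t\iota(p)}(\Z_p)$ we have
\begin{equation}\label{eq:euler}
\theta(\chi)=(1-\beta\chi(\fp)^{-1})\,\theta^\circ(\chi),\qquad\chi(\fp):=\chi(\iota(p)).
\end{equation}

\subsection{The derivative}
The next result compares, for a single prime, the cocycles attached in \cite[\S3.2]{Sp} to a logarithm and to the valuation. The deformation provides an explicit coboundary.

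\begin{prop}\label{prop:derivative}
Let $f$ be a harmonic system which has a deformation with parameter $\kappa$. Let $\chi$ be a character of $H$ with $\chi(\fp)=\beta$. Then $\theta(\chi)=0$ and
\[
\theta(\chi\ell)=(\ell_\fp(p)-\kappa)\,\theta^\circ(\chi).
\]
\end{prop}

\begin{proof}
The first assertion follows from \eqref{eq:euler}. For $x\in\Z_p^*$ we have
\[
w\,g_{1/x,n}=g_{x,n}\mat{-x}00{1/x}\mat10{p^nx}1.
\]
So (i) and (iii) give
\[
f'(t,wg_{1/x,n})-f'(t,g_{x,n})=2\log_p(x)\,\mu_t(x+p^n\Z_p)+o(1)
\]
as $n\to\infty$, uniformly in $x$. Put $\Sigma_n(h)=\sum_{x\in(\Z/p^n)^*}f'(t,hg_{x,n})$. By the ultrametric inequality,
\[
2\int_{\Z_p^*}\log_p(x)\,\mu_t(dx)=\lim_{n\to\infty}\bigl(\Sigma_n(w)-\Sigma_n(1)\bigr).
\]
From $Uf=f$ and (ii) we get $U^nf'=f'+n\kappa f$. Therefore
\begin{align*}
\Sigma_n(h)&=(U^nf')(t,h)-(U^{n-1}f')(t,h\delta)\\
&=f'(t,h)-f'(t,h\delta)+n\kappa\,\mu_t(h\Z_p^*)+\kappa f(t,h\delta).
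\end{align*}
As $w\Z_p^*=\Z_p^*$, the terms containing $n$ cancel in $\Sigma_n(w)-\Sigma_n(1)$.

Put $t'=t\iota(p)$, $f_0(t)=\mu_t(\Z_p)$ and $D(t)=f'(t,1)+f'(t,w\delta)$. We have $f(t,\delta)=\beta f_0(t')$. We also have $f(t,w\delta)=-f_0(t)$, because $w\delta\Z_p$ is the complement of $\Z_p$. Since $\delta w\delta=w$ in $\PGL_2$, formula \eqref{eq:equiv} gives $\beta D(t')=f'(t,\delta)+f'(t,w)$. Hence
\begin{equation}\label{eq:log}
2\int_{\Z_p^*}\log_p(x)\,\mu_t(dx)=\beta D(t')-D(t)-\kappa\bigl(f_0(t)+\beta f_0(t')\bigr).
\end{equation}
For $a\in\Z_p^*$ we have $\diag(a,1)w\delta=w\delta\diag(1,a)$. So (i) gives $D(t\iota(a))=D(t)+2\log_p(a)f_0(t)$. Thus $D_0=D-2\ell f_0$ is a function on $H$. Adding $2\ell(t)\mu_t(\Z_p^*)=2\ell(t)(f_0(t)-\beta f_0(t'))$ to \eqref{eq:log} we obtain
\begin{multline*}
2\int_{\Z_p^*}\ell(t\iota(x))\,\mu_t(dx)\\
=\beta D_0(t')-D_0(t)+2\ell_\fp(p)\beta f_0(t')-\kappa\bigl(f_0(t)+\beta f_0(t')\bigr).
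\end{multline*}
Multiply by $\chi(t)$ and average over $H$. For any function $\phi$ on $H$ the averages of $\chi(t)\beta\phi(t')$ and of $\chi(t)\phi(t)$ are equal. So the terms with $D_0$ cancel, and the others add up to $2(\ell_\fp(p)-\kappa)\theta^\circ(\chi)$.
\end{proof}

\section{$p$-adic $L$-functions of abelian surfaces}

\subsection{Measures attached to forms of weight two}
We call $A$ \emph{modular} if there is a cuspidal automorphic representation $\pi$ of $G$ with trivial central character such that $\pi_\infty$ is the holomorphic limit of discrete series of weight two and, for every prime $v$, the component $\pi_v$ is the generic member of the $L$-packet attached to $A/\Q_v$. This is the representation theoretic form of the paramodular conjecture \cite{BK}. It is known for a positive proportion of abelian surfaces by \cite{BCGP2}; see \cite[\S\S2.8, 2.9]{BCGP1} for the local components. By purity $\pi$ is tempered. Its component at $p$ is the representation of chapter~\ref{s:local}. We regard its finite part $\pi_f$ as a subspace of $\cS_{2,0}$.

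\begin{definition}
A form $F\in\cS_{2,0}$ is attached to $A$ if it is the image of $\varphi_1$ under a $G(\Q_p)$-equivariant map $\pi_p\to\cS_{2,0}$, $\varphi\mapsto F_\varphi$, and if for almost all $v$ it is an eigenvector of $T_v$ whose eigenvalue is the trace of Frobenius of $A$ at $v$.
\end{definition}

Such a form lies in $\cS_{2,0}^{\ord}$ for a suitable level $M$. Let $S$ again be the matrix of section~\ref{ss:hida}. Choose $\xi\in\GL_2(\Q_p)$ such that $\xi^{-1}t\xi=\diag(t_\fp,t_{\bar\fp})$ for $t\in K_p^*$. Then $S^\xi$ is antidiagonal with unit determinant, and we apply chapter~\ref{s:local} to it. For $t\in\cG$ the linear form $\varphi\mapsto a(F_\varphi;S,\bm(t\xi))$ factors through a map $\lambda_t:\cB\to\C$. By Lemma~\ref{lemma:cell},
\[
f_F(t,h):=\beta^{\ord_p\det h}C(F;t\xi h)=\lambda_t(\Delta(1_{h\Z_p})).
\]
Together with Lemma~\ref{lemma:C} this shows that $f_F$ is a harmonic system, with $\mu_t(X)=\lambda_t(\Delta(1_X))$. We write $\theta_F$ and $\theta_F^\circ$ for the objects attached to it in chapter~\ref{s:zeros}.

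\subsection{Interpolation}
We recall the theorem of Furusawa and Morimoto \cite[Thm.~1.2]{FM} in the case that we need. Let $\Sigma$ be a finite set of primes containing the divisors of $2N$ and of the discriminant of $K$. Fix spherical vectors outside $\Sigma$.

\begin{theorem}\label{thm:FM}
There is a constant $\kappa_2\ne0$ such that, for all finite order characters $\chi$ of $\cG$ unramified outside $\Sigma$ and all $F=\bigotimes_vF_v\in\pi_f$ with the fixed components outside $\Sigma$,
\[
\Bigl|\int_\cG\chi(t)\,a(F;S,\bm(t))\,dt\Bigr|^2=\kappa_2\,L(A/K,\chi,1)\prod_{v\in\Sigma}\frac{\cJ_{\chi_v}(F_v,F_v)}{L_{(v)}(\chi)}.
\]
Here $L_{(v)}(\chi)$ is the Euler factor of $L(A/K,\chi,1)$ at $v$.
\end{theorem}

The constant $\kappa_2$ contains the archimedean Bessel integral, which is computed in weight two in \cite{HY}. It cannot vanish: otherwise it would vanish for every positive definite $S$, and the formula would force all Fourier coefficients of all $F\in\pi_f$ to be zero.

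For a finite order character $\chi$ of $\cG$ such that $\chi\circ\iota$ has conductor $p^n$ we put
\[
e_p(\chi)=\begin{cases}(p/\alpha)^{2n}&\text{if }n>0,\\(1-\beta z)(1-\beta z^{-1})\,e(z)^2&\text{if $n=0$ and $z=\chi(\fp)$.}\end{cases}
\]
Put $\Lambda(\Gamma)=\Z_p[[\Gamma]]\otimes_{\Z_p}\Qpb$. From now on $\chi$ is a fixed finite order character of $\cG$ unramified at $p$.

\begin{prop}\label{prop:interpol}
{\rm(a)} There is a unique element $L_p(A/K,\chi)$ of the fraction field of $\Lambda(\Gamma)$ which is regular at every finite order character $\eta$ of $\Gamma$ and whose value at $\eta$ is $e_p(\chi\eta)L(A/K,\chi\eta,1)$.

\noindent{\rm(b)} There are forms $F,F^*$ attached to $A$, and an element $Q$ of this fraction field which is regular and non-zero at the trivial character, such that
\begin{gather}
Q(\eta)\,L_p(A/K,\chi)(\eta)=\theta_F(\chi\eta)\,\theta_{F^*}(\chi^{-1}\eta^{-1}),\label{eq:factor}\\
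Q(1)\,e(\chi(\fp))^2\,L(A/K,\chi,1)=\theta_F^\circ(\chi)\,\theta_{F^*}^\circ(\chi^{-1}).\label{eq:improved}
\end{gather}
The first formula is an identity of meromorphic functions of the continuous character $\eta$ of $\Gamma$.
\end{prop}

\begin{proof}
Let $\Sigma$ contain the primes where $\chi$ is ramified. Choose vectors $F_v\in\pi_v$ for $v\in\Sigma-\{p\}$. They define an embedding $\varphi\mapsto F_\varphi$ of $\pi_p$ into $\pi_f$. Put $F=F_{\varphi_1}$ and
\[
F^*(Z,g)=\overline{F_{\varphi_4}(-\bar Z,\bd(-1)g\bd(-1))}.
\]
The operation applied here to $F_{\varphi_4}$ is an antilinear involution of $\cS_{2,0}$. It commutes with the $T_v$ and the $U_i$. It conjugates the coefficients $a(\,\cdot\,;S,\bm(h)\bd(y))$. It carries a copy of $\pi_p$ to a copy of $\bar\pi_p\cong\pi_p$. So $(U_1,U)$ acts on $F^*$ by $(\alpha,\beta)$, and Lemma~\ref{lemma:chain} shows that $F^*$ is attached to $A$. On $\Q_p$ the measures of $F$ are $\lambda_t\circ\nu_1$, and those of $F^*$ are the complex conjugates of $\lambda_t\circ\nu_4$.

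Both sides in Theorem~\ref{thm:FM} are hermitian forms in $F_p$. We polarize and apply Prop.~\ref{prop:localint} and \eqref{eq:euler}. With
\[
Q(\eta)=\kappa_1\kappa_2\prod_{v\in\Sigma-\{p\}}\cJ_{(\chi\eta)_v}(F_v,F_v)\,L_{(v)}(\chi\eta)^{-1}
\]
we obtain \eqref{eq:improved} and, for all $\eta$ of finite order,
\begin{equation}\label{eq:product}
\theta_F(\chi\eta)\,\theta_{F^*}(\chi^{-1}\eta^{-1})=Q(\eta)\,e_p(\chi\eta)\,L(A/K,\chi\eta,1).
\end{equation}
The left side is given by an element of $\Lambda(\Gamma)$. If $v\ne p$ is not split then $\eta_v$ is trivial, and if $v\ne p$ is split then $\eta_v$ is unramified. So by Lemma~\ref{lemma:tame} the function $Q$ is a quotient of two elements of the group ring $\Qpb[\Gamma]$, and the denominator vanishes at no character of finite order.

Let $\eta_0$ be a character of finite order. For $v\ne p$ the representation $\pi_v$ has a non-zero Bessel functional for $S$ and any character of $T_S$. Indeed, either $v$ splits and $\pi_v$ is generic, or $v\nmid N$ and $\pi_v$ is an irreducible principal series; both cases are in \cite{RS2}. By a theorem of Waldspurger \cite{Wa}, recalled in \cite[\S1]{FM}, the existence of such a functional implies that the corresponding form $\cJ$ is not zero. We can therefore choose the $F_v$ so that $Q(\eta_0)\ne0$.

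Divide the left side of \eqref{eq:product} by $Q$. The quotient is regular, with the required value, at $\eta_0$ and at almost all other characters of finite order. A non-zero element of $\Lambda(\Gamma)$ has finitely many zeros, so the quotient is independent of all choices. This proves (a). For (b) take $\eta_0=1$.
\end{proof}

We define $L_p(A/K,\chi,s)$ to be the value of $L_p(A/K,\chi)$ at $\langle\,\cdot\,\rangle^s$. It is analytic near $s=0$. No period appears because we have identified $\C$ with $\Qpb$. Dividing the complex values by a period divides $L_p$ by the same number, and leaves \eqref{eq:order} and \eqref{eq:leading} unchanged.

\section{Exceptional zero conjecture}\label{s:ezc}

\subsection{$\cL$-invariants}\label{ss:linv}
Let $\varepsilon$ be the cyclotomic character, and let $\nr(x)$ be the unramified character of $G_{\Q_p}$ which sends arithmetic Frobenius to $x$. The rational Tate module $V=V_pA$ has an unramified quotient $\nr(\beta)\oplus\nr(\alpha)$, and the kernel is its Tate dual. So $V$ has a unique $G_{\Q_p}$-stable flag $V_1\subset V_2\subset V_3\subset V$ whose graded pieces are, in this order, the four distinct characters
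\[
\varepsilon\nr(\alpha)^{-1},\quad\varepsilon\nr(\beta),\quad\nr(\beta),\quad\nr(\alpha).
\]
The extension $(V_3/V_1)\otimes\nr(\beta)$ has a class
\[
q_A\in H^1(\Q_p,\Q_p(1))=\Q_p^*\,\widehat\otimes\,\Q_p,
\]
well defined up to a non-zero scalar.

We have $\ord_p(q_A)\ne0$. In fact $A$ has bad semistable reduction, so the monodromy operator on $D_{\rm st}(V)$ is not zero \cite{CI}. It links two Frobenius eigenvalues with ratio $p$. A comparison of complex absolute values shows that these are the two eigenvalues of $V_3/V_1$. Hence $V_3/V_1$ is not crystalline.

\begin{definition}
We put $\cL(A)=\log_p(q_A)/\ord_p(q_A)$. For $\mathfrak q=\fp,\bar\fp$ we put $\cL_{\mathfrak q}(A)=\ell_{\mathfrak q}(q_A)/\ord_p(q_A)$.
\end{definition}

Thus $\cL_\fp(A)=\cL(A)+\ell_\fp(p)=-\cL_{\bar\fp}(A)$.

\subsection{A relation in the Hecke algebra}
Let $F\ne0$ be attached to $A$. Choose $M$ so that $F\in\cS_{2,0}^{\ord}$ and so that $F$ has the eigenvalues of $A$ at all $v\nmid Mp$. Let $\TT\subset\End_\Lambda(\bS)$ be the $\Lambda$-algebra generated by the $T_v$ and $U_1^{\pm1},U_2^{\pm1}$. The form $F$ defines a homomorphism $\TT[1/p]\to E$. Let $R$ be the completion of $\TT[1/p]$ at its kernel, and let $\fm$ be the maximal ideal of $R$. We regard $j=\log_p(1+Y_2)/\log_p(1+p)$ as an element of $\fm$.

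\begin{prop}\label{prop:hecke}
There is an element $\widetilde\cL\in R$ with $\widetilde\cL\equiv\cL(A)\bmod\fm$ such that $\beta U=1-\widetilde\cL\,j$.
\end{prop}

\begin{proof}
Let $j>0$ and let $k>3$ be large. Consider a cuspidal representation which contributes to $\cS_{k,j}^{\ord}$. Its four Hecke parameters at $p$ have the valuations $0$, $k-2$, $k+2j-1$ and $2k+2j-3$. These differ by at least $2$. So the component at $p$ is an irreducible unramified principal series with regular character, and $U_1,U_2$ act semisimply. By Theorem~\ref{thm:hida}, the compact ring $\TT$ therefore embeds into a product of copies of $\Qpb$ indexed by the eigenforms of such weights.

To each of these eigenforms belongs a four-dimensional representation of $G_\Q$, unramified outside $Mp$, on which arithmetic Frobenius at $v$ has trace $T_v$. Its restriction to $G_{\Q_p}$ is upper triangular with the diagonal characters
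\[
\chi_1=\varepsilon\chi_4^{-1},\quad\chi_2=\varepsilon\chi_3^{-1},\quad\chi_3=\nr(U)\varepsilon^{-j},\quad\chi_4=\nr(U_1)\varepsilon^{2-k-j}.
\]
This is \cite[Thms.~2.7.1, 2.7.2]{BCGP1}, after passing to the dual. The $\chi_i$ are specializations of characters with values in $\TT^*$. By Chebotarev's theorem the traces are specializations of a continuous pseudocharacter $\mathrm t:G_\Q\to\TT$. For $g\in G_\Q$ and $g_1,\dots,g_4\in G_{\Q_p}$ we have
\[
\mathrm t\bigl(g\,(g_1-\chi_1(g_1))\cdots(g_4-\chi_4(g_4))\bigr)=0,
\]
because this holds at every eigenform.

The reduction of $\mathrm t$ modulo $\fm$ is the trace of $V$. By Faltings' theorem $V$ is absolutely irreducible, since $\End_\Q A=\Z$. Hence $\mathrm t$ is the trace of a representation $\rho:G_\Q\to\GL_4(R)$ whose image spans the matrix algebra \cite{Rq}. The entries of $\rho$ are linear combinations of translates of $\mathrm t$, so they are continuous modulo every power of $\fm$. The trace form is non-degenerate, and so
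\begin{equation}\label{eq:CH}
(\rho(g_1)-\chi_1(g_1))\cdots(\rho(g_4)-\chi_4(g_4))=0.
\end{equation}
Choose $g_0\in G_{\Q_p}$ such that the $\chi_i(g_0)$ are distinct modulo $\fm$. By \eqref{eq:CH} there is a basis in which $\rho(g_0)=\diag(\chi_1(g_0),\dots,\chi_4(g_0))$. Now take $g_i=g\in G_{\Q_p}$ in \eqref{eq:CH}, and take the three other elements equal to $g_0$. We see that the entries of $\rho(g)-\chi_i(g)$ in rows $\ge i$ and columns $\le i$ vanish. Thus $\rho|_{G_{\Q_p}}$ is upper triangular with diagonal $\chi_1,\dots,\chi_4$.

The entry $\rho_{23}$ gives a cocycle $x=\rho_{23}\chi_3^{-1}$ with values in $R(\varepsilon\vartheta)$, where $\vartheta=\nr(U)^{-2}\varepsilon^{2j}$. Its reduction $x_0$ modulo $\fm$ represents a non-zero multiple of $q_A$. Put $u=\beta U-1\in\fm$ and $\fb=(u,j)$. Then $\vartheta-1$ is a homomorphism $G_{\Q_p}\to\fb/\fm\fb$. By local class field theory it corresponds to
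\[
a\longmapsto-2\,(u\ord_pa+j\log_pa)\qquad(a\in\Q_p^*).
\]
The cocycle relation gives
\[
x(gg')-x(g)-\varepsilon(g)x(g')\equiv(\vartheta(g)-1)\,\varepsilon(g)x_0(g')\mod\fm\fb.
\]
By the Artin--Rees lemma, $\fb/\fm\fb$ embeds into the finite-dimensional $E$-vector space $R/(\fm\fb+\fm^n)$ for large $n$. Apply an $E$-linear retraction to the last formula. It shows that the cup product of $\vartheta-1$ and $x_0$ is a coboundary. The cup product is evaluation of a character on a Kummer class, so
\[
u\ord_p(q_A)+j\log_p(q_A)\in\fm\fb.
\]
As $\ord_p(q_A)\ne0$ we get $u+\cL(A)j=r_1u+r_2j$ with $r_1,r_2\in\fm$. Put $\widetilde\cL=(\cL(A)-r_2)/(1-r_1)$.
\end{proof}

\begin{corollary}\label{cor:deform}
The harmonic system $f_F$ has a deformation with parameter $-\cL(A)$.
\end{corollary}

\begin{proof}
Put $\bS_1=\bS\otimes_\Lambda E[j]/(j^2)$, where $Y_1$ is sent to $0$. After enlarging $E$ we may view $F$ as an element of $\bS_1/j\bS_1$. The finite-dimensional space $\bS_1$ is the direct sum of its localizations at the maximal ideals of $\TT[1/p]$. Choose a lift $\widetilde F$ of $F$ in the summand which is an $R$-module. Then $\fm\widetilde F\subset j\bS_1$, hence $j\fm\widetilde F=0$. By Prop.~\ref{prop:hecke},
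\[
\beta U\widetilde F=(1-\cL(A)j)\widetilde F.
\]
Extend $C$ linearly to $\bS_1$ and define $f'$ by
\[
\beta^{\ord_p\det h}C(\widetilde F;t\xi h)=f_F(t,h)+jf'(t,h).
\]
Formula \eqref{eq:equiv} and the three conditions of Definition~\ref{def:harm}\,(b) follow from Lemma~\ref{lemma:C} by taking the coefficient of $j$.
\end{proof}

\subsection{Main results}
Combining Prop.~\ref{prop:derivative} with Cor.~\ref{cor:deform} we obtain a formula for the $\cL$-invariant of $A$ in terms of Fourier coefficients.

\begin{theorem}\label{thm:fourier}
Let $F$ be a form attached to $A$, and let $\chi$ be a ring class character of conductor prime to $p$ with $\chi(\fp)=\beta$. Then $\theta_F(\chi)=0$ and
\[
\frac d{ds}\,\theta_F(\chi\langle\,\cdot\,\rangle^s)\Big|_{s=0}=\cL_\fp(A)\,\theta_F^\circ(\chi).
\]
\end{theorem}

We can now prove the statements of the introduction.

\begin{theorem}\label{thm:main}
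Let $A/\Q$ be a modular abelian surface of conductor $N$ with $\End_\Q A=\Z$. Let $p$ be an odd prime of ordinary reduction which divides $N$ exactly once, and let $K$ be an imaginary quadratic field in which all prime divisors of $N$ split. Let $\chi$ be a ring class character of $K$ of conductor prime to $p$ with $\chi(\fp)=\beta$. Then:

\noindent{\rm(a)} $\ord_{s=0}L_p(A/K,\chi,s)\ge2$.

\noindent{\rm(b)} $L_p''(A/K,\chi,0)=2\,\cL_\fp(A)\,\cL_{\bar\fp}(A)\,(1-\beta/\alpha)^4\,L(A/K,\chi,1)$.
\end{theorem}

\begin{proof}
Take $F$, $F^*$ and $Q$ as in Prop.~\ref{prop:interpol}\,(b). Apply Theorem~\ref{thm:fourier} to $(F,\chi)$ and to $(F^*,\chi^{-1})$. By \eqref{eq:factor},
\[
L_p(A/K,\chi,s)=-\cL_\fp(A)^2\,Q(1)^{-1}\,\theta_F^\circ(\chi)\,\theta_{F^*}^\circ(\chi^{-1})\,s^2+O(s^3).
\]
Now use \eqref{eq:improved}, together with $e(\beta)=(1-\beta/\alpha)^2$ and $\cL_{\bar\fp}(A)=-\cL_\fp(A)$.
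\end{proof}

\begin{corollary}\label{cor:exact}
For given $A$ and $p$ there is at most one field $K$ with $\cL_\fp(A)=0$. For every other $K$, and $\chi$ as in Theorem~\ref{thm:main}, we have
\[
\ord_{s=0}L_p(A/K,\chi,s)=2\quad\Longleftrightarrow\quad L(A/K,\chi,1)\ne0.
\]
In that case $L(A/K,\chi\eta,1)\ne0$ for all but finitely many characters $\eta$ of $\Gamma$ of finite order.
\end{corollary}

\begin{proof}
Let $x\in K^*$ generate a positive power of $\fp$, and put $\gamma_K=x/\bar x\in K_\fp^*=\Q_p^*$. Since $\ell$ vanishes on $K^*$ and on the local units outside $p$, we have $\ell_\fp(\gamma_K)=0$. Thus
\[
\cL_\fp(A)=\cL(A)-\log_p(\gamma_K)/\ord_p(\gamma_K).
\]
Suppose that this vanishes for two distinct fields $K$ and $K'$. Then some non-zero power of $\gamma_K$ equals a power of $\gamma_{K'}$ in $\Q_p^*$. That power lies in $K\cap K'=\Q$ and has norm $1$, so it is $\pm1$. This contradicts $\ord_p(\gamma_K)>0$. The equivalence now follows from Theorem~\ref{thm:main}, since $\alpha\ne\beta$. If it applies then $L_p(A/K,\chi)\ne0$, and so this function has only finitely many zeros.
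\end{proof}

\begin{remarks}
(a) The splitting of the prime divisors of $N/p$ was used only for the existence of local Bessel functionals in Prop.~\ref{prop:interpol}. Theorem~\ref{thm:fourier} holds for every imaginary quadratic field in which $p$ splits.

\noindent(b) The cyclotomic conjecture for $A$ is not proved here. Fourier coefficients of a holomorphic form give no access to cyclotomic twists. We also leave open the case of supersingular reduction and the case of toric rank two. For a split torus of rank two the $\cL$-invariant should be a determinant, and the four characters of section~\ref{ss:linv} are no longer distinct.
\end{remarks}

\end{document}
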